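\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\newcommand{\R}{\mathbb R}
\newcommand{\sR}{{}^*\mathbb R}
\newcommand{\Ran}{\mathbb R_{\mathrm{an,exp}}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fL}{\mathfrak L}
\newcommand{\Lb}{\Lambda_{\mathrm b}}

\title{Almost regular germs generate an o-minimal structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

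\begin{document}

\begin{abstract}
I construct an o-minimal expansion of $\Ran$ that defines all of Ilyashenko's almost regular germs, as conjectured by Speissegger. Its Hardy field is quasianalytic with respect to transserial asymptotic expansions, contains the Ilyashenko fields of Speissegger and of Galal, Kaiser and Speissegger, and is closed under composition and inversion. The structure also defines the transition maps of analytic families of hyperbolic saddles, resonant or not, jointly in the variable and the parameters.
\end{abstract}

\maketitle

\section{Introduction}

The \textbf{almost regular} germs at $+\infty$ come from Ilyashenko's work on Dulac's problem \cite{Il}. Such a germ extends to a bounded holomorphic function on a standard quadratic domain $\{z+C\sqrt{1+z}:\re z>0\}$ and has there an asymptotic expansion $\sum p_i(z)e^{-\nu_iz}$. Here $0\le\nu_0<\nu_1<\cdots\to\infty$, the $p_i$ are real polynomials, and $p_0$ is a nonzero constant. In the coordinate $-\log x$, these germs include the transition maps of hyperbolic saddles of planar analytic vector fields.

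Speissegger \cite{Sp} embedded them in a quasianalytic Hardy field $\mathcal F$ closed under $(f,g)\mapsto f\circ\log\circ g$, and he conjectured that they generate an o-minimal structure. Galal, Kaiser and Speissegger \cite{GKS} enlarged $\mathcal F$ to a quasianalytic Hardy field $\mathcal K$ containing the Hardy field of $\Ran$, and they restated the conjecture. O-minimality had been proved by Kaiser, Rolin and Speissegger \cite{KRS} when all $p_i$ are constant, which covers non-resonant saddles.

Quasianalyticity is understood as in \cite{Sp,GKS}:

\begin{df}
Let $\cH$ be a field of germs at $+\infty$, let $\fL\subseteq\cH$ be a multiplicative group of positive germs, linearly ordered by growth, and let $T$ be an $\R$-algebra embedding of $\cH$ into the Hahn field $\R(\!(\fL)\!)$. Then $(\cH,\fL,T)$ is a \textbf{qaa field} if, for all $f\in\cH$ and $\fn\in\fL$, the sum of the terms of $Tf$ with monomial $\ge\fn$ equals $Tg$ for some $g\in\cH$ with $f-g=o(\fn)$.
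\end{df}

\begin{thm}\label{main}
There is an o-minimal expansion $\mathcal R$ of $\Ran$ with the following properties.
\begin{enumerate}
\item The Hardy field $\cH$ of all germs at $+\infty$ definable in $\mathcal R$ contains $\mathcal F$ and $\mathcal K$. In particular, every almost regular germ is definable.
\item There is a qaa field structure $(\cH,\fL,T)$. The field $\cH$ is closed under differentiation, its infinitely increasing germs form a group under composition acting on $\cH$, and each of its germs is bounded by an iterate of $\exp$.
\item Let $\xi_\lambda$ be a real analytic family of planar vector fields such that $\xi_0$ has a hyperbolic saddle. Near the separatrices and near $\lambda=0$, the transition map of $\xi_\lambda$ between analytic transversals is definable as a function of the point and of $\lambda$.
\end{enumerate}
\end{thm}

Part (1) proves the conjecture. Part (2) strengthens the main theorems of \cite{Sp,GKS} by allowing arbitrary composition and inversion. Part (3) settles the general hyperbolic case raised in the last section of \cite{Sp}. It makes the return maps near a hyperbolic polycycle a definable family, so their numbers of isolated fixed points are locally bounded in $\lambda$. For a different approach to that bound, see Mourtada \cite{Mo}.

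The proof places each point of an ultrapower in a \emph{chart}, where large quantities are sorted into finitely many scales and functions are expanded one scale at a time. Such expansions go back to \cite{Il}, and in one variable the charts are analytic versions of van der Hoeven's transbases \cite{vdH}. The normalization follows the pattern of \cite{BM,RSW}.

The closest work in several variables is OpenAI's manuscript \cite{OAI}, which claims uniform bounds for limit cycles of polynomial vector fields. It uses flags of free and dependent scales, complex paths adapted to them, an induction on the bounded variables, and a reduction to the finiteness of isolated zeros. The general plan here is the same, and I claim no novelty for it. That manuscript works with its own class of passage maps, including degenerate ones not covered here. As far as I know, it neither treats arbitrary almost regular germs nor proves definability. None of its results is used below.

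Charts are defined in Section \ref{charts}. Sections \ref{qa}, \ref{subst} and \ref{norm} establish quasianalyticity, closure under substitution and normalization. O-minimality follows in Section \ref{omin}. Section \ref{hardy} determines the Hardy field, and Section \ref{saddle} treats transition maps.

I rely on two facts. The first is classical.

\begin{fact}[Phragm\'en--Lindel\"of]\label{PL}
A bounded holomorphic function on a right half-plane that is $O(e^{-Nx})$ on the real axis, for every $N$, is zero.
\end{fact}

The second combines Lion's uniform finiteness theorem \cite{Li} with Wilkie's theorem of the complement \cite{Wi}.

\begin{fact}\label{LW}
For each $n$, let $\cI_n$ be an algebra of $C^\infty$ functions $\R^n\to\R$ containing the polynomials. Suppose that this family is closed under composition, partial derivatives and reciprocals of nowhere vanishing functions, and that every system of $n$ equations from $\cI_n$ has finitely many nonsingular solutions. Then the expansion of the real field by these functions is o-minimal. Its definable sets arise from their zero sets by finite unions, finite intersections, products with $\R$, permutations and projections of coordinates, and topological closure.
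\end{fact}

\section{Charts}\label{charts}

\subsection*{Convention}
Fix a nonprincipal ultrapower $\sR$ of $\R$ over $\mathbb N$. I use transfer and countable saturation freely. The letters $c,C,\epsilon,N,n$ denote standard constants, with $\epsilon>0$. For $u,v\in{}^*\mathbb C$, write $u\preceq v$ if $|u|\le C|v|$ for some $C$, and $u\asymp v$ if $u\preceq v\preceq u$. Write $u\prec v$, $u\sim v$ or $u\approx v$ if $u/v$, $u/v-1$ or $u-v$, respectively, is infinitesimal. Relations between functions are meant pointwise.

Suppose that $D=\bigcap_n{}^*U_n$ for a decreasing sequence of open sets $U_n\subseteq\mathbb C^d$. A standard condition that holds on $D$ then holds on some $U_n$. A \textbf{function on $D$} is a holomorphic function on some $U_n$ that is real at real points. Two functions are identified if they agree on $D$.

\begin{df}
A \textbf{chart} $\fc$ consists of \textbf{small coordinates} $w=(w_1,\dots,w_p)$, \textbf{scales} $z_1,\dots,z_m$ and a base point. It has domains $D_i$ and rings $K_i$ of functions on $D_i$, defined by induction on $i\le m$. Functions on $D_i$ are also regarded as functions on the later domains.

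Let $D_0$ be the set of infinitesimal points of ${}^*\mathbb C^p$, let $K_0=\R\{w\}$ be the ring of convergent power series, and put $z_0=1$. I use the following terminology at each stage $i$.
\begin{itemize}
\item $\Lambda_i$ is the real span of $z_1,\dots,z_i$. The \textbf{level} of $L=\sum c_lz_l$ is the largest $l$ with $c_l\ne0$ (or $0$ if $L=0$), and $L$ is \textbf{positive} if this $c_l$ is. The functions $e^L$ are the \textbf{monomials}, and $e^L$ has the level of $L$.
\item $J_i=\{F\in K_i:F\preceq e^{-\epsilon z_i}\text{ on $D_i$ for some }\epsilon\}$ for $i\ge1$. Also $I_i=J_1+\dots+J_i$ and $O_i=K_0+I_i$.
\item A \textbf{unit} is an element $\varphi+R$ with $\varphi\in K_0$, $\varphi(0)\ne0$ and $R\in I_i$. A monomial times a unit is called \textbf{normal}.
\end{itemize}
Stage $i\ge1$ is obtained as follows.
\begin{enumerate}
\item The scale $z_i$ is either \textbf{free}, that is, a new complex coordinate, or \textbf{bound}. A bound scale has the form $z_i=e^Lu$, where $L$ is positive of some level $k<i$ and $u\in O_k$ is a positive unit.
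\item Consider the points of $D_{i-1}$ (of $D_{i-1}\times{}^*\mathbb C$ if $z_i$ is free) at which
\begin{equation}\label{dom}
z_{i-1}\prec z_i,\qquad \re z_{i-1}\prec\re z_i,\qquad \re z_i\ge|z_i|^{1-\epsilon}\ \text{ for all }\epsilon.
\end{equation}
Then $D_i$ consists of those points that can be joined to a real point by an internal path of such points.
\item $K_i$ consists of the functions $F$ on $D_i$ such that, for every $N$, there is a finite sum $S=\sum c_\nu e^{-\nu z_i}$, with $\nu\in\R$ and $c_\nu\in K_{i-1}$, for which $F-S\preceq e^{-Nz_i}$ on $D_i$.
\end{enumerate}
The \textbf{base point} $a$ is a chosen real point of $D_m$.
\end{df}

I omit the index when $i=m$, and I write $\fc_i$ for the chart formed by the first $i$ stages. The span $\Lb$ of the bound scales is contained in $K$, whereas a free scale need not belong to $K$. For example, if $z_1$ is free and $z_2=e^{z_1}$, then $f(z_2)\in K_2$ for every almost regular $f$.

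The domains have the form required by the convention. Put $U_{0,n}=\{|w|<1/n\}$. For large $n$, consider the points over $U_{i-1,n}$ at which
\[
n|z_{i-1}|<|z_i|,\qquad n\re z_{i-1}<\re z_i,\qquad |z_i|^{1-1/n}<\re z_i,
\]
and let $U_{i,n}$ be the union of the components of this set that contain real points. Saturation gives $D_i=\bigcap_n{}^*U_{i,n}$. Let $V_{i,n}$ be the set of real points of $U_{i,n}$. A holomorphic function on $U_{i,n}$ that vanishes on $V_{i,n}$ is zero.

\begin{lemma}\label{basic}
Let $i\ge1$.
\begin{enumerate}
\item $K_i$ is an $\R$-algebra, and each of its elements is $\preceq e^{Cz_i}$ for some $C$. It is \textbf{complete}: it contains every function on $D_i$ that is approximated to each order $e^{-Nz_i}$ by elements of $K_i$.
\item If $q\in D_i$ and $q'-q\preceq e^{-\epsilon z_i(q)}$, then $q'\in D_i$ and $z_l(q')\approx z_l(q)$ for $l\le i$.
\item $K_i$ and $J_i$ are closed under partial derivatives with respect to the coordinates.
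\end{enumerate}
\end{lemma}

\begin{proof}
Use induction on $i$. By \eqref{dom}, the elements of $K_{i-1}$ are $\preceq e^{\epsilon z_i}$ for every $\epsilon$. This gives (1).

In (2), the segment from $q$ to $q'$ projects into $D_{i-1}$, and the earlier scales vary infinitesimally on it. The partial derivatives of $z_i$ lie in $K_{i-1}$, so they are $\preceq e^{\epsilon z_i(q)/2}$ on the segment. Hence $z_i$ also varies infinitesimally, and \eqref{dom} persists.

By (2) and Cauchy's estimates, $F\preceq e^{-Nz_i}$ on $D_i$ implies $\partial F\preceq e^{-(N-\epsilon)z_i}$. The derivative of a finite sum $S$ as above is another such sum, so (3) follows.
\end{proof}

Thus $O$ is a ring closed under derivatives, and $I$ is an ideal of $O$ containing all monomials $\prec1$. The monomials are ordered lexicographically by $\preceq$ at every point of $D$. Therefore two normal elements compare everywhere on $D$ as they do at $a$.

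\section{Quasianalyticity}\label{qa}

\begin{prop}\label{uniq}
Let $m\ge1$, and let $F$ be a bounded function on $D$ with $F\preceq e^{-Nz_m}$ at all real points of $D$, for every $N$. Then $F=0$.
\end{prop}

The proof restricts $F$ to the integral curves of a vector field. Define $X$ on each $D_i$ by
\[
Xw=-w,\qquad X\log(z_l/z_{l-1})=1\quad\text{for free }z_l.
\]
The scale $z_1$ is always free; put $\tau=z_1$. On an integral curve we have $w=\omega/\tau$, and $z_l=s_l\tau z_{l-1}$ for free $z_l$, with constants $\omega$ and $s_l$.

Let $e^{L_i}u_i$ be the last bound scale among $z_1,\dots,z_i$, with $L_i=0$ and $u_i=1$ if there is none. Let $k(i)<i$ be the level of $L_i$, and let $n_i$ be the number of free scales after it, up to $z_i$. The sequence $k(i)$ is nondecreasing. Put $h_0=0$, $\pi_0=1$ and
\[
h_i=L_i+\log u_i+n_i\log z_1,\qquad \pi_i=z_i\,\pi_{k(i)}.
\]
Then $z_ie^{-h_i}$ is constant on integral curves. Note that $h_i$ is already defined on $D_k$ for $k\ge\max(k(i),1)$.

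\begin{lemma}\label{rates}
On such a $D_k$, the function $\re(h_i-h_{i-1})$ is positive infinite, and
\[
Xh_i\sim c\,\pi_{k(i)},\qquad X(h_i-h_{i-1})\sim c'\pi_l
\]
for some $c,c'>0$ and $l\le k(i)$. On $D_i$ we have $Xz_i\sim c\,\pi_i$. Moreover, $Xu\prec1$ for $u\in O$, and $XL\succeq1$ for nonzero $L\in\Lambda$.
\end{lemma}

\begin{proof}
Since $k(i)$ is nondecreasing, $\pi_0\prec\pi_1\prec\cdots$. Suppose that the estimate for $Xz_l$ is known for $l<i$. Then $XL\sim c\pi_l$, with $c>0$, for positive $L$ of level $l<i$. The coefficients of $X$ on $D_l$ are $\preceq|z_l|^l$, so $XR\prec1$ for $R\in J_l$ by Lemma \ref{basic}(3). Also $X\varphi\prec1$ for $\varphi\in K_0$. Hence $Xu\prec1$ for $u\in O_{i-1}$.

If $z_i$ is free, then $h_i-h_{i-1}=\log z_1$, and $X\log z_1=1$. If $z_i$ is bound, then
\[
h_i-h_{i-1}=(L_i-L_{i-1})+\log(u_i/u_{i-1})-n_{i-1}\log z_1.
\]
Here $L_i-L_{i-1}$ is positive of level at most $k(i)$, because $z_i$ dominates the earlier bound scales at $a$. The first term therefore dominates, both in real part and after applying $X$. The same reasoning applies to $h_i$, and $Xz_i=z_iXh_i$. The last two assertions follow as in the first paragraph.
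\end{proof}

\begin{lemma}\label{rays}
For large $n$, every point of $V_{m,n}$ is the initial point of an integral curve of $X$ that is defined for all larger $\tau$, stays in $V_{m,n}$, and lies in $D$ for infinite $\tau$.
\end{lemma}

I call these curves \textbf{rays}.

\begin{proof}
By Lemma \ref{rates}, there is $c>0$ such that $X\log(z_i/z_{i-1})\ge c$ on $V_{i,n}$ for large $n$. If the curve has been constructed in $V_{i-1,n}$, the explicit formulas above lift it to stage $i$. The ratio $z_i/z_{i-1}$ grows at least like $\tau^c$, so the lift stays in $V_{i,n}$ and enters every $V_{i,n'}$. Induction on $i$ finishes the proof.
\end{proof}

\begin{lemma}\label{complexrays}
Fix a ray and $1\le i\le m$. There is a holomorphic map $\gamma_i$, defined for $\re\zeta>0$ and $|\zeta|$ large, that parametrizes a tail of the projection of the ray to $\fc_i$ for real $\zeta$. For infinite $\zeta$, it satisfies $\gamma_i(\zeta)\in D_i$ and $z_i(\gamma_i(\zeta))\sim\zeta$.
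\end{lemma}

\begin{proof}
Use induction on $i$, and put $k=k(i)$. Add real constants to the $h_j$, $j\le i$, so that $z_j=e^{h_j}$ on the ray, and put $g_j=h_j-h_{j-1}$. I regard these as functions of a variable $t$ in the sector $|\arg t|<\pi/4$. If $k\ge1$, this is done by composing with $\gamma_k(t)$. If $k=0$, it is done by setting $\tau=e^t$ and $w=\omega/\tau$, so that $h_j=jt+\text{const}$. I claim that, for infinite $t$,
\begin{enumerate}
\item[(a)] each $\re g_j$ is positive infinite, and $dh_i/dt\approx c>0$;
\item[(b)] if $\im t$ is finite, each $dg_j/dt$ has infinitesimal argument.
\end{enumerate}
This is clear for $k=0$, so let $k\ge1$. By analytic continuation $\gamma_k$ is an integral curve of $X$, and by Cauchy's estimates $dz_k/dt\sim1$. So $d/dt$ is $X$ divided by a factor $\sim c\pi_k$. Lemma \ref{rates} now gives (a), as well as $dg_j/dt\sim c\pi_l/\pi_k$ with $c>0$ and $l\le k$. For $l\le k$, the function $\arg z_l$ is bounded and harmonic on the domain of $\gamma_k$ near infinity, and it vanishes for real $t$. It is therefore infinitesimal when $t$ is infinite and $\im t$ is finite. This proves (b).

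Put
\[
\Delta=\sum_{j=1}^i\Bigl(e^{-g_j/2}+\frac1{h_j}\Bigr),\qquad \eta=h_i+\log(1-\Delta).
\]
By (a), $\Delta\to0$ in the sector, so $d\eta/dt\to c$ in a smaller sector. Hence $\eta$ has a holomorphic inverse on a half-strip $\{\re\eta>C,\ |\im\eta|<\pi/2\}$. On this half-strip, $\im t$ is bounded and has the sign of $\im\eta$. Put $\zeta=e^\eta$. Define $\gamma_i(\zeta)$ by keeping the coordinates of $\fc_k$ just used and giving each free $z_j$, $k<j\le i$, the value $e^{h_j}$. Then $z_j=e^{h_j}$ for all $j\le i$, and $z_i=\zeta/(1-\Delta)\sim\zeta$.

It remains to check \eqref{dom} for infinite $\zeta$; an arc from $\zeta$ to $|\zeta|$ then supplies the required path. By symmetry, assume $\im t\ge0$, and put $\theta_j=\im h_j$. Integrating (b) vertically from the real axis gives $0=\theta_0\le\theta_1\le\dots\le\theta_i$. Also $\theta_i=\im\eta-\arg(1-\Delta)<\pi$. So all terms are nonnegative in
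\[
\im(1-\Delta)=\sum_j\Bigl(\Bigl|\frac{z_{j-1}}{z_j}\Bigr|^{1/2}\sin\frac{\theta_j-\theta_{j-1}}2+\frac{\theta_j}{|h_j|^2}\Bigr).
\]
Since $\pi/2-\theta_j>\arg(1-\Delta)\ge\frac12\im(1-\Delta)$, we obtain $\cos\theta_j>0$ and
\[
\cos\theta_j\succeq|z_{j-1}/z_j|^{1/2}(\theta_j-\theta_{j-1}),\qquad \cos\theta_j\succeq|h_j|^{-2}.
\]
The second estimate gives $\re z_j\succeq|z_j|/\log^2|z_j|$. The first gives
\[
\re z_{j-1}\le|z_{j-1}|(\cos\theta_j+\theta_j-\theta_{j-1})\preceq|z_{j-1}/z_j|^{1/2}\re z_j.
\]
As $z_{j-1}\prec z_j$ by (a), this proves \eqref{dom}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uniq}]
Choose $n$ so large that Lemma \ref{rays} applies and $F$ is holomorphic and bounded on $U_{m,n}$. For any ray starting in $V_{m,n}$, Fact \ref{PL} gives $F\circ\gamma_m=0$. Since $F$ is analytic along the ray, it vanishes at the initial point. So $F$ vanishes on $V_{m,n}$.
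\end{proof}

\begin{cor}\label{lead}
Let $k\le m$ and $0\ne F\in K_k$.
\begin{enumerate}
\item $F=\fm(\varphi+R)$, where $\fm$ is a monomial of level at most $k$, $0\ne\varphi\in K_0$ and $R\in I_k$.
\item If $\fn$ is a monomial and $F\preceq\fn$ at all real points of $D_m$, then $\fm\preceq\fn$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Use induction on $k$. By Proposition \ref{uniq} for $\fc_k$, there is $N$ such that the approximating sum to order $N$ has a nonzero coefficient $c_\nu$ with $\nu<N$. For the least such $\nu$ we have $e^{\nu z_k}F-c_\nu\in J_k$. Apply the inductive hypothesis to $c_\nu$.

(2) We may assume $m\ge1$. Choose a ray starting at a point where the lowest homogeneous part of $\varphi$, of degree $d$ say, is nonzero. For infinite $\tau$ we have $F\asymp\fm\tau^{-d}$ on this ray. If $\fm\succ\fn$, then $\fm/\fn\succeq e^{\epsilon\tau}$, a contradiction.
\end{proof}

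I shall use the following consequences without comment. The monomial $\fm$ and the series $\varphi$ are unique. I write $\ord F$ for the order of vanishing of $\varphi$ at $0$, so $F$ is normal if and only if $\ord F=0$. An element of $K_k$ that is bounded at the real points of $D_m$ lies in $O_k$. If it is dominated there by a monomial $\prec1$, it lies in $I_k$. The sum $O=K_0\oplus J_1\oplus\dots\oplus J_m$ is direct. I write $u_{\le j}$ for the component of $u\in O$ in $O_j$; this truncation commutes with derivatives.

\section{Closure under substitution}\label{subst}

Let $\fc'$ be a second chart, whose data carry primes. An element $L+u$ of $\Lambda'+O'$ is given the level and sign of $L$.

\begin{df}
Let $\sigma$ assign to each small coordinate of $\fc$ an infinitesimal element of $O'$, and to each free scale an element of $\Lambda'+O'$. It is a \textbf{morphism} $\fc'\to\fc$ if, for $i=1,\dots,m$ in turn, $z_i\circ\sigma$ is a positive element of $\Lambda'+O'$ of larger level than $z_{i-1}\circ\sigma$, and lies in $\Lb'+O'$ when $z_i$ is bound.

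The morphism is \textbf{pointed} if $\sigma(a')=a$. In that case I call $\fc'$ an \textbf{extension} of $\fc$, and functions pulled back by $\sigma$ keep their names.
\end{df}

A positive element $g$ of level $l$ satisfies $g\sim cz_l'$ and $\re g\sim c\re z_l'$ on $D'$, with $c>0$. So the conditions up to index $i$ imply that $\sigma$ maps $D'$ into $D_i$, and the next composite is defined. If $\sigma(a')=a$, the conditions on signs and levels are automatic.

\begin{prop}\label{sub}
If $\sigma:\fc'\to\fc$ is a morphism and $F\in K$, then $F\circ\sigma\in K'$.
\end{prop}

\begin{proof}
Use induction on $m+m'$. If $m'=0$, then $m=0$, and the statement concerns convergent power series. Let $m'\ge1$.

\emph{Case 1: $m\ge1$ and $z_m\circ\sigma$ has level $m'$.} By induction, $K_{m-1}\circ\sigma\subseteq K'$. The case without scales shows that $e^u\in K'$ for $u\in O'$, so $e^{-\nu z_m}\circ\sigma\in K'$. The approximating sums of $F$ therefore pull back into $K'$. Since $\re(z_m\circ\sigma)\asymp\re z'_{m'}$, completeness gives $F\circ\sigma\in K'$.

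\emph{Case 2: otherwise.} Write $\sigma=\bar\sigma+\rho$, where $\rho$ consists of the components in $J'_{m'}$. Then $\rho\preceq e^{-\epsilon z'_{m'}}$. By Lemma \ref{basic}(2), the segment from $\sigma(q)$ to $\bar\sigma(q)$ lies in $D$ for each $q\in D'$, and the scales vary infinitesimally on it.

I claim that $\bar\sigma$ is a morphism $\fc'_{m'-1}\to\fc$. Suppose it is a morphism to $\fc_{i-1}$. If $z_i$ is free, there is nothing to check. If $z_i$ is bound, write $z_i\circ\sigma=L+u$ with $L\in\Lb'$. By induction, $z_i\circ\bar\sigma-L\in K'_{m'-1}$. This function is bounded on $D'$, so it lies in $O'_{m'-1}$. This proves the claim.

By induction, all $\partial^\alpha F\circ\bar\sigma$ lie in $K'_{m'-1}$. On the segments above, every derivative of $F$ is $\preceq e^{\epsilon z'_{m'}}$. Taylor's formula gives
\[
F\circ\sigma-\sum_{|\alpha|<n}(\partial^\alpha F\circ\bar\sigma)\frac{\rho^\alpha}{\alpha!}\preceq e^{-(n-1)\epsilon z'_{m'}},
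\]
and completeness applies again.
\end{proof}

Morphisms therefore preserve boundedness, units and normality, and they can be composed. Also, $O$ is closed under applying analytic functions defined near the standard parts of their arguments. In particular, normal elements are invertible, $e^g$ is normal for $g\in\Lambda+O$, and the logarithm of a positive normal element lies in $\Lambda+O$.

The next three lemmas produce morphisms.

\begin{lemma}\label{perturb}
Let $\sigma:\fc'\to\fc$ be a morphism, and let $\rho$ be a tuple from $K'$ with $\rho\preceq e^{-\epsilon z_m\circ\sigma}$ (or $\rho\prec1$, if $m=0$). Then $\sigma+\rho$ is a morphism, and $z_i\circ(\sigma+\rho)-z_i\circ\sigma$ is an infinitesimal element of $O'$ for each $i$.
\end{lemma}

\begin{proof}
The difference is infinitesimal by Lemma \ref{basic}(2). It lies in $K'$ by induction on $i$ and Proposition \ref{sub}.
\end{proof}

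\begin{lemma}\label{complete}
Let $j<m$, and let $\sigma:\fd\to\fc_j$ be a morphism from a chart with base point $b$. Suppose that the scales of $\fd$ at $b$ are $\prec z_{j+1}(a)$, and that the distance from $\sigma(b)$ to the projection of $a$ is $\preceq e^{-\epsilon z_{j+1}(a)}$. Then one can append to $\fd$ a scale $z'$ of the same type as $z_{j+1}$, with value $\approx z_{j+1}(a)$, so that $\sigma$ extends to a morphism to $\fc_{j+1}$ with $z_{j+1}\circ\sigma\approx z'$.
\end{lemma}

\begin{proof}
If $z_{j+1}$ is free, append a free scale with the same value. If it is bound, then $z_{j+1}\circ\sigma=\fm u$ is normal, and its value at $b$ is $\approx z_{j+1}(a)$ by Lemma \ref{basic}(2). Let $k$ be the level of $\fm$, and append the bound scale $z'=\fm u_{\le k}$. The difference $\fm(u-u_{\le k})$ lies in the ideal $I$ of $\fd$.
\end{proof}

If $\sigma$ is pointed, so is its extension. Repeating the lemma then yields an extension of $\fc$, which I call the \textbf{completion}.

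One can also add small coordinates to a chart, or \textbf{insert} a free or bound scale whose value at $a$ is infinite and not $\asymp$ to that of any old scale. The old scales remain unchanged. Induction on $l$ shows that $K_l$ is contained in the ring attached to the new position of $z_l$, so the result is an extension.

\begin{lemma}\label{value}
Let $y\in\sR$. After adding one small coordinate, or inserting one free scale of value $\preceq y$, some element of $\Lambda+O$ has the value $y$ at the base point. If $y-L(a)$ is infinite for all $L\in\Lambda$, the second alternative occurs and the element can be taken in $\Lambda$.
\end{lemma}

\begin{proof}
Subtracting real multiples of the scales, from the largest down, gives $y=L(a)+r$. Here $r$ is finite, or infinite and not $\asymp$ to any scale. Add a small coordinate with value $r-\operatorname{st}(r)$ in the first case, and insert a free scale with value $|r|$ in the second.
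\end{proof}

Applying this to $\log|y|$ when $y\ne0$ shows that every $y\in\sR$ is the value of an element of $K$ in some extension.

\section{Normalization}\label{norm}

A bound scale may depend on the small coordinates, so setting one of them equal to zero can take a point out of $D$. For this reason I solve equations one level at a time, and I stop when the solution is no longer close to $a$. Let $e_p$ be the coordinate vector of $w_p$, and put $\partial_p=\partial/\partial w_p$.

\begin{lemma}\label{hyper}
Let $G\in O$ have $K_0$-component $\psi$, with $\psi(0)=0\ne\partial_p\psi(0)$. Then there are $j\le m$, a chart $\fd$ and a morphism $\iota:\fd\to\fc_j$ such that:
\begin{enumerate}
\item $\fd$ has the coordinates of $\fc_j$ other than $w_p$, the map $\iota$ preserves these coordinates, and the base point $b$ of $\fd$ is the projection of $a$;
\item $\fd$ has $j$ scales, of the same types as $z_1,\dots,z_j$ and with infinitely close values;
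\item $G_{\le j}\circ\iota=0$;
\item $\delta:=w_p(a)-(w_p\circ\iota)(b)$ is infinitesimal, and $\delta\preceq e^{-\epsilon z_j(a)}$ for some $\epsilon$;
\item if $j<m$, then $\delta\succ e^{-\epsilon z_{j+1}(a)}$ for all $\epsilon$.
\end{enumerate}
If $G(a)=0$, then $j=m$.
\end{lemma}

\begin{proof}
For $j=0$, properties (1)--(4) come from the implicit function theorem for $\psi$. Suppose that they hold for $j$ and that (5) fails. By Lemma \ref{complete}, append a scale $z'$ to $\fd$ and extend $\iota$ to a morphism to $\fc_{j+1}$. Put
\[
g(q,\rho)=G_{\le j+1}(\iota(q)+\rho e_p).
\]
By (3), $g(q,0)\preceq e^{-2\epsilon z'(q)}$ for some $\epsilon$. On the disc $|\rho|\le|e^{-\epsilon z'(q)}|$, the function $g$ is defined by Lemma \ref{basic}(2), and $\partial_\rho g\approx\partial_p\psi(0)$ and $\partial_\rho^2g\preceq1$. So $g$ has a unique zero $\rho(q)$ in this disc. The zero is simple, and $\rho\preceq e^{-2\epsilon z'}$. By transfer and uniqueness, $\rho$ is a function on the domain of $\fd$.

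The Newton iterates $\rho_0=0$, $\rho_{n+1}=\rho_n-g(\cdot,\rho_n)/\partial_\rho g(\cdot,\rho_n)$ lie in the ring of $\fd$, by Lemma \ref{perturb} and Proposition \ref{sub}. They satisfy $\rho-\rho_n\preceq e^{-2^{n+1}\epsilon z'}$, so $\rho$ lies in that ring by completeness. Then $\iota+\rho e_p$ satisfies (1)--(4) for $j+1$. This process stops at some $j\le m$.

Finally, the mean value theorem gives $\delta\asymp G_{\le j}(a)$. If $G(a)=0$ and $j<m$, this is $\preceq e^{-\epsilon z_{j+1}(a)}$, contradicting (5).
\end{proof}

Call an extension of $\fc$ \textbf{simple} if it has at most $p$ small coordinates and each of its bound scales is $\asymp$ to a bound scale of $\fc$ at the base points.

\begin{prop}\label{normal}
Let $F\in K$.
\begin{enumerate}
\item There is a simple extension in which $F$ is zero or normal.
\item If $m\ge1$ and $\ft\in K$ is normal, there is a simple extension, with all scales $\preceq z_m$ at the base points, in which $F$ is normal or $F\preceq\ft$.
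\end{enumerate}
\end{prop}

\begin{proof}
I prove both parts by induction on $p$ and, for fixed $p$, on $d=\ord F$. There is nothing to prove if $F=0$ or $d=0$, and this covers $p=0$. So let $d\ge1$. After dividing $F$ and $\ft$ by a monomial and changing $w$ linearly, we have $F=\varphi+R$ with $\partial_p^d\varphi(0)\ne0$. Apply Lemma \ref{hyper} to $G=\partial_p^{d-1}F$.

\emph{Case 1: $\delta=0$.} Then $j=m$, and $\iota$ is a simple extension with $p-1$ small coordinates. The induction on $p$ applies.

\emph{Case 2: $\delta\ne0$, and $\delta$ is not $\asymp$ to any monomial of $\fd$ at $b$.} By Lemma \ref{value}, insert into $\fd$ a free scale of value $\preceq\log|\delta|$, so that $\delta$ is the value of $\rho=\pm e^L$ for some linear combination $L$ of the scales. By Lemma \ref{hyper}(4) and Lemma \ref{perturb}, $\iota+\rho e_p$ is a pointed morphism to $\fc_j$. By Lemma \ref{hyper}(5), it can be completed. The result is simple and has $p-1$ small coordinates. This settles (1), and it settles (2) unless the new scale is $\succ z_m$.

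In that remaining situation, $j=m$ and $\delta$ is smaller than every monomial. Discard the new scale, and apply (2) to $F\circ\iota$ and $\ft\circ\iota$ in $\fd$. In the resulting chart, choose a monomial $\mu\preceq e^{-z_m\circ\iota}$ with $\mu\prec\ft\circ\iota$, and with $\mu\prec F\circ\iota$ if the latter is normal. Add a small coordinate $v$ whose value is $\delta$ divided by the value of $\mu$. Then $\sigma=\iota+\mu ve_p$ is a pointed morphism. The derivatives of $F$ are bounded, so $F\circ\sigma-F\circ\iota\preceq\mu$. Hence $F\circ\sigma$ is normal or $\preceq\ft\circ\sigma$.

\emph{Case 3: $\delta\sim c\mu(b)$, for a monomial $\mu$ of $\fd$ and a real $c\ne0$.} Then $\mu\prec1$, so $j\ge1$. Put $F_i=(\partial_p^iF_{\le j})\circ\iota/i!$, and note that $F_{d-1}=0$. Since $\fd$ has $p-1$ small coordinates, we may apply (2) to $F_0,\dots,F_{d-2}$ in turn. This replaces $\fd$ by a simple extension, with scales $\preceq z_j$, in which each of these $F_i$ is normal or $\preceq\mu^{d+1-i}$.

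Add a small coordinate $v$, with its value chosen so that $\sigma=\iota+\mu(c+v)e_p$ is a pointed morphism to $\fc_j$. Let $\fn$ be a $\preceq$-largest element among $\mu^d$ and those $F_i\mu^i$ that are normal. Put
\[
P(Y)=\sum_{i\le d-2}c_iY^i+c_dY^d,\qquad c_i\approx\frac{F_i\mu^i}{\fn},\quad c_d\approx\frac{\partial_p^d\varphi(0)}{d!}\cdot\frac{\mu^d}{\fn},
\]
with real coefficients. This polynomial is nonzero and has no term of degree $d-1$. As $c\ne0$, it is not a multiple of $(Y-c)^d$, so $P^{(l)}(c)\ne0$ for some $l<d$.

The functions $\iota$, $\mu$ and $\fn$ do not depend on $v$, and $\partial_p^dF_{\le j}\approx\partial_p^d\varphi(0)$ on $D_j$. Taylor's formula for $\partial_p^iF_{\le j}$, on the segment from $\iota$ to $\sigma$, therefore gives
\[
\partial_v^i\bigl((F_{\le j}\circ\sigma)/\fn\bigr)\approx P^{(i)}(c),\qquad 0\le i\le d.
\]
Thus $(F_{\le j}\circ\sigma)/\fn$ is bounded, and its $K_0$-component has order at most $l$.

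Now pass to the completion. If $j<m$, then $F-F_{\le j}\preceq e^{-\epsilon z_{j+1}}$, while $\fn$ involves only smaller scales. So $(F-F_{\le j})/\fn\in I$. We have found a simple extension, with scales $\preceq z_m$, in which $\ord F<d$. The inductive hypotheses apply.
\end{proof}

\begin{prop}\label{expo}
Every $G\in K$ belongs to $\Lb+O$ in some extension.
\end{prop}

\begin{proof}
Use induction on the number of bound scales $z$ with $z(a)\preceq G(a)$. A simple extension does not increase this number. So we may assume that $G=\fm u$ is normal, infinite and positive. Let $k$ be the level of $\fm$ and put $\bar G=\fm u_{\le k}$, so that $G-\bar G\in I$.

If $\bar G(a)$ is not $\asymp$ to any scale, insert $\bar G$ as a bound scale. Otherwise $z_i(a)\sim c\bar G(a)$ for some $i>k$ and $c>0$. If $z_i$ is bound, apply the inductive hypothesis to $G-z_i/c$.

If $z_i$ is free, extend $\fc_{i-1}$ by Lemma \ref{value} so that some $g\in\Lambda+O$ has the value $z_i(a)-c\bar G(a)$. All scales so far are $\prec z_i(a)$, so we can append $\bar G$ as a bound scale. Substituting $c\bar G+g$ for $z_i$ gives a pointed morphism to $\fc_i$. Its completion is the required extension.
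\end{proof}

\begin{thm}\label{directed}
Any two charts have a common extension. An element of $K$ that vanishes at the base point is zero in some extension, and any other element is normal in some extension.
\end{thm}

\begin{proof}
The second statement is Proposition \ref{normal}(1). For the first, adding the small coordinates of $\fc$ to $\fc'$ gives a common extension of $\fc'$ and $\fc_0$. Suppose that a common extension of $\fc'$ and $\fc_{i-1}$ has been found. If $z_i$ is bound, apply Proposition \ref{expo} to it. If $z_i$ is free, apply Lemma \ref{value} to $z_i(a)$. In either case we obtain a pointed morphism to $\fc_i$.
\end{proof}

\section{O-minimality}\label{omin}

\begin{df}
A real function $g$ of $n$ variables is \textbf{represented} at $y\in\sR^n$ if there are a chart and $\beta\in K^n$ with $\beta(a)=y$ such that $g\circ\beta$ is defined at the real points of $D$ and agrees there with an element of $K$.

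Let $\cI_n$ be the set of $C^\infty$ functions $\R^n\to\R$ all of whose partial derivatives, of every order $\ge0$, are represented at every point of $\sR^n$. Let $\mathcal R$ be the expansion of the real field by all these functions.
\end{df}

The choice of $\beta$ does not matter. Indeed, let $\beta'$ be any tuple, in any chart, with value $y$. By Theorem \ref{directed}, $\beta=\beta'$ in a common extension, and there $g\circ\beta'\in K$. It follows that a composition of represented functions is represented.

Polynomials are represented everywhere, by Lemma \ref{value}. The function $1/x$ is represented at every $y\ne0$, by Theorem \ref{directed}. An analytic function is represented at each finite point whose standard part lies in its domain, by a chart without scales. Together with the chain rule, this shows that the $\cI_n$ have the closure properties in Fact \ref{LW}.

\begin{thm}\label{ominimal}
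The structure $\mathcal R$ is o-minimal.
\end{thm}

\begin{proof}
By Fact \ref{LW}, it suffices to show that each $g\in\cI_n$ has finitely many isolated zeros. Otherwise $g$ has a nonstandard isolated zero $y\in\sR^n$, with $y_1\notin\R$ say. By Theorem \ref{directed}, there are a chart and $\beta\in K^n$ with
\begin{equation}\label{zero}
\beta(a)=y\qquad\text{and}\qquad g\circ\beta=0\ \text{ at the real points of }D.
\end{equation}
Let $c$ be the standard part of $y_1$ if $y_1$ is finite, and let $c=0$ otherwise. After a further extension, $\beta_1-c=e^Lu$ is normal. Here $L\ne0$, because $y_1-c$ is infinite or infinitesimal. Lemma \ref{rates} gives
\[
\frac{X\beta_1}{\beta_1-c}=XL+\frac{Xu}{u}\ne0.
\]
So $\beta$ is not locally constant at $a$, and \eqref{zero} shows that $y$ is not isolated. This is a contradiction.
\end{proof}

Substituting $2t_i/(1+t_i^2)$ for the variables of a restricted analytic function produces an element of $\cI_n$. Hence restricted analytic functions are definable in $\mathcal R$.

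\section{The Hardy field}\label{hardy}

In this section I construct a qaa field $\cH$ from charts in one variable. I then show that it is the Hardy field of $\mathcal R$.

\subsection*{The construction}
A \textbf{germ chart} has no small coordinates and has $z_1$ as its only free scale. Its real points are all the positive infinite values of $z_1$. Every nonzero element of its ring $K$ is normal, so $K$ is a field. Giving the chart \textbf{depth} $k$ means substituting the iterated logarithm $\log_kx$ for $z_1$. This turns $K$ into a field of germs at $+\infty$.

Each $F\in K_i$ has a unique expansion $\sum c_\nu e^{-\nu z_i}$ with $c_\nu\in K_{i-1}$ and finitely many exponents below any bound. Define $TF=\sum T(c_\nu)e^{-\nu z_i}$ by induction, with $T$ the identity on $\R$. This is a ring homomorphism, and it is injective by Proposition \ref{uniq}. By induction on $i$, every truncation of $TF$ lies in $T(K_i)$. Also, each nonzero $F$ is asymptotic to the leading term of $TF$. So $K$ is a qaa field.

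Call $F$ \textbf{purely infinite} if all monomials of $TF$ are $\succ1$. Call a germ chart \textbf{pure} if its bound scales are purely infinite.

Suppose that $\fc$ and $\fc'$ are pure charts with depths, and that every scale of $\fc$, viewed as a germ, lies in $\Lambda'$, and in $\Lb'$ if it is bound. I then say that $\fc'$ \textbf{contains} $\fc$. In this case monomials of $\fc$ are monomials of $\fc'$. If $z_i$ has level $l$ in $\fc'$, Proposition \ref{sub} gives $K_i\subseteq K_l'$. The two expansions of $F\in K_i$ agree, by induction on $i$, because both are determined by the approximating sums of $F$.

\begin{lemma}\label{pure}
Let $\fc$ be a pure chart of depth $k$.
\begin{enumerate}
\item $\fc$ is contained in a pure chart of depth $k+1$.
\item Every purely infinite $G\in K$ lies in $\Lb$ after inserting at most one bound scale, and the chart stays pure. So the same operation puts any given element of $K$ into $\Lb+O$.
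\item Any two pure charts are contained in a third.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put a new free scale $t$ at the bottom, and make $z_1=e^t$ bound.

(2) Subtract multiples of bound scales from $G$ until the remainder $H$ is zero or not $\asymp$ to any of them. The remainder is purely infinite. If $H\ne0$, let $l$ be the level of its leading monomial. All its monomials have level at most $l$, so $H\in K_l$, and we can insert $|H|$.

(3) Make the depths equal by (1). Then apply (2) successively to the bound scales of one chart, regarded as elements of the other.
\end{proof}

Let $\cH$ be the union of the fields $K$, and $\fL$ the union of the monomial groups, over all pure charts of all depths. By Lemma \ref{pure}(3), $(\cH,\fL,T)$ is a qaa field. Its germs are bounded by iterates of $\exp$, by Lemma \ref{basic}(1).

The charts with $z_{i+1}=e^{z_i}$ show that $\cH$ contains $x$ and all $\log_kx$. It is closed under differentiation by Lemma \ref{basic}(3), and under $\exp$ by Lemma \ref{pure}(2). It is closed under $\log$ and restricted analytic functions by the remarks after Proposition \ref{sub}. Every germ definable in $\Ran$ is built from $x$ by these last three operations and the field operations \cite{DMM}. So $\cH$ contains the Hardy field of $\Ran$.

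Every $f\in\cH$ is definable in $\mathcal R$. Indeed, each derivative of $f$ lies in the field of a pure chart together with $x$, so it is represented at every positive infinite point. Since $f$ is analytic on a half-line, $t\mapsto f(C+t^2)$ belongs to $\cI_1$ for large $C$. Taking $f=\exp$ shows that $\mathcal R$ expands $\Ran$.

\subsection*{Closure under Ilyashenko's construction}
A \textbf{power domain} is a set $\{\zeta:\re\zeta>|\zeta|^{1-\epsilon},\ |\zeta|>C\}$. Every standard quadratic domain contains one, as does every standard power domain of \cite{GKS}. The holomorphic functions below are real on the real axis.

\begin{prop}\label{ilya}
Let $\fc$ be a pure chart, let $y\in\Lb+O$ be positive and infinite, and let $f$ be bounded and holomorphic on a power domain. Suppose that for every $N$ there is a holomorphic $f_N$ with $f-f_N=O(e^{-N\zeta})$ on a power domain, such that the germ $f_N\circ y$ lies in $K$. Then $f\circ y\in K$.
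\end{prop}

\begin{proof}
Let $j$ be the level of $y$, and write $y=\bar y+\rho_{j+1}+\dots+\rho_m$ with $\bar y\in K_j$ and $\rho_l\in J_l$. By \eqref{dom}, $\bar y$ maps $D_j$ into every power domain. By Cauchy's estimates, each derivative of $f$ and of $f_N$ is bounded on some power domain.

We have $f_N\circ y\in O$. The function $f_N\circ\bar y-(f_N\circ y)_{\le j}$ is bounded on $D_j$. At real points it is $\preceq e^{-\epsilon z_{j+1}}$, or zero if $j=m$. So it vanishes, by Proposition \ref{uniq}. Thus $f_N\circ\bar y\in K_j$, and $f\circ\bar y\in K_j$ by completeness.

Since $K_j$ is a differential field, $f^{(n)}\circ\bar y\in K_j$ for all $n$. Now add $\rho_{j+1},\dots,\rho_m$ to the argument one at a time. At step $l$, Taylor's formula and completeness put the composites with all $f^{(n)}$ into $K_l$.
\end{proof}

The fields $\mathcal F$ and $\mathcal K$ are unions of fields of the following kind; see \cite[Section 4]{Sp} and \cite[Section 2]{GKS}. One fixes suitable infinitely increasing germs $y_0\succ\dots\succ y_k$ definable in $\Ran$; for $\mathcal F$, these are $y_i=\log_ix$. Starting from $\R$, for $i=k,\dots,0$, one passes to the fraction field of an algebra of germs $f\circ y_i$. Here $f$ is bounded and holomorphic on a standard quadratic or power domain and has there an asymptotic expansion $\sum c_re^{-r\zeta}$. The coefficients $c_r$ are holomorphic, and $c_r\circ y_i$ belongs to the preceding field.

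Choose a pure chart with all $y_i$ in $\Lb+O$. By Proposition \ref{ilya}, every step stays inside its field $K$. Hence $\mathcal F\cup\mathcal K\subseteq\cH$.

\subsection*{Closure under composition and inversion}

\begin{lemma}\label{curve}
Let $\fc$ be any chart, and let $\gamma$ be a germ of a real curve with coordinates in $\cH$ and $\gamma(x)\in D$ for infinite $x$. Then $F\circ\gamma\in\cH$ for all $F\in K$.
\end{lemma}

\begin{proof}
Take a pure chart whose field contains the coordinates of $\gamma$. Suppose that $\gamma$ defines a morphism from it to $\fc_{i-1}$. Then $z_i\circ\gamma$ lies in its field, by Proposition \ref{sub} if $z_i$ is bound. By Lemma \ref{pure}(2), we can enlarge the pure chart so that $\gamma$ is a morphism to $\fc_i$. For $i=m$, apply Proposition \ref{sub}.
\end{proof}

\begin{prop}\label{comp}
If $f,g\in\cH$ and $g\to+\infty$, then $f\circ g$ and the compositional inverse of $g$ belong to $\cH$.
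\end{prop}

\begin{proof}
If $f$ comes from a chart of depth $k$, apply Lemma \ref{curve} to $\gamma=\log_kg$. This gives $f\circ g\in\cH$.

In a germ chart, the logarithm of a positive infinite element of $K$ is asymptotic to a positive multiple of a scale. For a bound scale, this is an earlier scale. So some $\log_ng$ is asymptotic to $cz_1$, with $c>0$. Taking two more logarithms gives $n$ and $k$ with
\[
E:=\log_ng-\log_kx\to0.
\]
Choose a pure chart, of depth $k'\ge k$, whose field contains $E$ and all $\log_lx$ with $l<k'$. If $k<k'$, then $\log_{n+1}g-\log_{k+1}x=\log(1+E/\log_kx)$ also lies in this field. So we may assume $k=k'$. After composing with iterates of $\exp$ and $\log$, it suffices to invert $z_1+E(z_1)$, where $E\in I$ in a germ chart $\fc$.

Take a chart with one small coordinate $w$ and one free scale $t$, with base point $w=-E(a)$, $t=a+E(a)$. Map it to $\fc_1$ by $z_1=t+w$, and complete. The element $G=w+E(t+w)$ has $K_0$-component $w$ and vanishes at the base point. Lemma \ref{hyper} gives a germ chart with free scale $t$, and an element $h$ of its field, such that $h+E(t+h)=0$. So $t+h(t)$ is the required inverse. It belongs to $\cH$ by Lemma \ref{curve}.
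\end{proof}

\subsection*{Definable germs}
Call $A\subseteq\R^n$ \textbf{approximable} if, for every $y\in{}^*A$ and every positive $\eta\in\sR$, there are a chart and $\beta\in K^n$ such that $|\beta(a)-y|<\eta$ and $\beta$ maps the real points of $D$ into ${}^*A$.

\begin{lemma}\label{approx}
Every set definable in $\mathcal R$ is approximable.
\end{lemma}

\begin{proof}
Zero sets of functions in $\cI_n$ are approximable, as in \eqref{zero}. Approximability is preserved by finite unions, products with $\R$, permutations, projections and closure. I show below that the intersection of two \emph{closed} approximable sets $A$ and $B$ is approximable. The projections of closed approximable sets then form a family stable under all operations in Fact \ref{LW}, and the lemma follows.

Let $y\in{}^*(A\cap B)$, and assume $\eta\le1/(1+|y|)$. Let $M$ be the convex ring of numbers bounded by a finite iterate of $\exp$ at $1/\eta$. By saturation, choose $\eta'>0$ with $1/\eta'\notin M$. Approximate $y$ within $\eta'$ by a tuple $\beta$ for $A$ and a tuple $\beta'$ for $B$. By Theorem \ref{directed}, we may take both in one chart, in which the components of $\beta$ and $\beta-\beta'$ are zero or normal.

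Let $z_1,\dots,z_j$ be the scales with value in $M$. A monomial $\succ1$ has its value in $M$ exactly when its level is at most $j$. If $j=m$, it follows that $\beta=\beta'$, and we are done. Otherwise truncation gives $\bar\beta\in K_j^n$ with
\[
\beta-\bar\beta\preceq e^{-\epsilon z_{j+1}},\qquad \beta'-\bar\beta\preceq e^{-\epsilon z_{j+1}}.
\]
In particular, $|\bar\beta(a)-y|<\eta$.

The monomial of each bound scale after $z_j$ has level greater than $j$, so $z_{j+1}$ is free. Let $q$ be a real point of $D_j$. Give $z_{j+1}$ any positive value $\succ z_j(q)$, and set $z_l=z_1z_{l-1}$ for each later free scale. This defines a real point of $D$. Indeed, the quotient of a bound scale by an earlier bound scale is $\succeq e^{\epsilon z_1}$, and each bound scale after $z_j$ is $\succeq e^{\epsilon z_{j+1}}$. The value of $z_{j+1}$ can exceed any given element of $\sR$, and $A$ and $B$ are closed. Hence $\bar\beta(q)\in{}^*(A\cap B)$.
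\end{proof}

Let now $f$ be a definable germ at $+\infty$. Apply Lemma \ref{approx} to its graph, at a point with positive infinite first coordinate. We get a chart and $\beta_1,\beta_2\in K$ with $\beta_2=f(\beta_1)$ at the real points of $D$. After an extension, $\beta_1$ is normal and infinite.

Fix a ray. Its coordinates belong to $\cH$ as functions of $\tau$, by Lemma \ref{curve} and induction on the scales. By the same lemma, so do $\beta_1$ and $\beta_2$ along the ray. Proposition \ref{comp} gives $f=\beta_2\circ\beta_1^{-1}\in\cH$. Thus $\cH$ is the Hardy field of $\mathcal R$, and Theorem \ref{main}(1,2) is proved.

\section{Transition maps}\label{saddle}

Let $\xi_\lambda$ be as in Theorem \ref{main}(3). The separatrices depend analytically on $\lambda$. Straightening them and dividing by a unit gives $\dot x=x$, $\dot y=-yB(x,y,\lambda)$, with $r:=B(0,0,\lambda)>0$. Multiplying $y$ by $\exp\int_0^x(B(s,0,\lambda)-r)\,ds/s$ makes $B=r$ on $\{y=0\}$. Linearizing the equation on $\{x=0\}$ then makes $B=r$ on both axes. After rescaling, the system is
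\[
\dot x=x,\qquad \dot y=-y\bigl(r+xy\,g(x,y,\lambda)\bigr),
\]
with $g$ holomorphic near $\{|x|,|y|\le3,\ \lambda=0\}$.

I treat $r$ as an independent parameter. Let $\Phi(Z,r,\lambda)=y(Z)$ for the solution with $x(0)=e^{-Z}$ and $y(0)=1$. The transition map between arbitrary analytic transversals is obtained from $\Phi(-\log x,r(\lambda),\lambda)$ by composing with restricted analytic maps. So it suffices to show that $\Phi$ is definable on $[C,\infty)\times Q$, for large $C$ and a small closed box $Q$ of parameters.

Put $x=e^{t-Z}$, $Y=e^{-rt}$ and $y=Ye^v$. Then
\begin{equation}\label{picard}
v(t)=\int_0^txY\,G(x,Y,v,\lambda)\,dt',
\end{equation}
where $G=-e^vg(x,Ye^v,\lambda)$ is holomorphic and bounded for $|x|,|Y|\le2$ and $|v|\le1/3$.

Allow complex $Z,r,\lambda$ with $\kappa:=\min(\re Z,\re rZ)>0$, and let $t$ run through the segment $[0,Z]$. There $|x|,|Y|\le1$ and $|xY|\le e^{-\kappa}$. When $|Z|e^{-\kappa}$ is small, the right side of \eqref{picard} is a contraction on $\{\sup|v|\le1/4\}$. So $\Phi=e^{-rZ+v(Z)}$ is holomorphic in this region, and $v=O(|Z|e^{-\kappa})$.

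\begin{prop}\label{dulac}
All partial derivatives of $\Phi$ are represented at every point of ${}^*([C,\infty)\times Q)$.
\end{prop}

Composing $\Phi$ with a rational map of Euclidean space onto $[C,\infty)\times Q$ then gives an element of some $\cI_n$. This proves Theorem \ref{main}(3).

\begin{proof}
At points with $Z$ finite, $\Phi$ is analytic. So consider a point with $Z$ infinite. Let $(r_0,\lambda_0)$ be the standard part of its parameters, and put $\alpha=r_0-r$ and $S=\alpha Z$.

\emph{The chart.} By Lemma \ref{value} and Propositions \ref{normal} and \ref{expo}, the values of $Z$ and $S$ are taken by zero or normal elements of $\Lb+O$ in some chart. Let $j$ be the level of the first one. Discard their components in $J_l$ for $l>j$, obtaining $\bar Z,\bar S\in K_j$, and pass to $\fc_j$. Add small coordinates $u_1,u_2$ and a tuple $u_3$ of small coordinates, and put
\[
Z=\bar Z+u_1,\qquad S=\bar S+u_2,\qquad r=r_0-S/Z,\qquad \lambda=\lambda_0+u_3.
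\]
Choose the new coordinates of the base point so that $(Z,r,\lambda)$ takes the given value.

In this chart $Z$ is normal and has the top level, while $S$ has smaller level and is bounded or normal. Hence $\alpha\prec1$, $\re S\prec\re Z$, and $|Z|e^{-\kappa}\preceq e^{-cZ}$ on $D$ for some $c>0$. The operators $\partial_Z,\partial_r,\partial_\lambda$ are $K$-linear combinations of the $\partial/\partial u_i$. So it suffices to prove $v(Z)\in K$.

Let $\omega(t)=\int_0^te^{\alpha t'}dt'$ be the \'Ecalle--Roussarie compensator \cite{Ro}. Then $\dot\omega=1+\alpha\omega$, and $\omega(t)\preceq e^{\epsilon Z}$ on $[0,Z]$ for every $\epsilon$. Moreover $\omega(Z)=Z(e^S-1)/S$ lies in $K$, whether $S$ is bounded or normal.

Put $E=e^{-Z}$. Let $\mathcal P$ be the ring of polynomials in $\omega(t)$ whose coefficients are holomorphic functions of $(x,Y,E,r,\lambda)$, real at real points, defined for $|x|,|Y|<2$ and $(E,r,\lambda)$ near $(0,r_0,\lambda_0)$. At $t=Z$ we have $x=1$ and $Y=e^{-rZ}\in I$, so every element of $\mathcal P$ evaluates to an element of $K$. The estimates below hold on $D$, uniformly for $t\in[0,Z]$.

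\emph{Claim: for $P\in\mathcal P$ and any $N$, there is $P^+\in\mathcal P$ with $\int_0^txYP\,dt'-P^+\preceq e^{-NZ}$.}

Expand $xYP$ in the terms $x^iY^k\omega^l$, where $i,k\ge1$ and $l$ is bounded. For large $n$, the terms with $\min(i,k)\ge n$ contribute $\preceq e^{-NZ}$, so discard them. Only finitely many of the remaining pairs satisfy $i=kr_0$. For those,
\[
x^iY^k\omega^l=E^i(1+\alpha\omega)^{k-1}\omega^l\,\dot\omega,
\]
which has a primitive in $\mathcal P$. For the other pairs, use
\[
\frac d{dt}(x^iY^k\omega^l)=(i-kr+l\alpha)\,x^iY^k\omega^l+l\,x^iY^k\omega^{l-1}.
\]
Since $\min(i,k)<n$, the numbers $i-kr+l\alpha$ are uniformly bounded away from zero for $r$ near $r_0$. Termwise integration therefore preserves convergence on $|x|,|Y|<2$ and gives a primitive in $\mathcal P$. Its value at $t=0$, where $x=E$, $Y=1$ and $\omega=0$, also lies in $\mathcal P$. This proves the claim.

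We have $v\preceq e^{-cZ}$. Suppose that $v-P\preceq e^{-NZ}$ with $P\in\mathcal P$ and $N\ge c$. Then $P\preceq e^{-cZ}$. By Taylor's formula in $v$, the function $G(x,Y,v,\lambda)$ agrees with an element of $\mathcal P$ up to $O(e^{-NZ})$. Equation \eqref{picard} and the claim give $P^+\in\mathcal P$ with $v-P^+\preceq e^{-(N+c)Z}$. Starting from $P=0$, we approximate $v(Z)$ to every order by elements of $K$. As $Z$ has the top level, completeness gives $v(Z)\in K$.
\end{proof}

\section{Concluding remarks}

The paper \cite{Sp} proposes to reach o-minimality through quasianalytic algebras in several variables and a normalization procedure, and it notes the difficulty of choosing monomials for them. Here the monomials depend on a point of the ultrapower. This allows a compensator $\omega$ to be expanded in one way where $\alpha Z$ is finite and in another where it is infinite. Uniformity is recovered only at the end, from Fact \ref{LW}, so the argument gives no effective bounds.

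I do not prove that $\mathcal R$ is model complete. Nor does Theorem \ref{main} cover semi-hyperbolic singularities. Their normalizing maps are in general holomorphic only on sectors, which become strips in the logarithmic coordinate, and Proposition \ref{uniq} does not apply to such functions. Including them would seem to require a version of Section \ref{qa} for Ilyashenko's functional cochains.

\end{document}
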